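\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\bS{{\mathbb S}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\bM{{\mathbf M}}
\def\fm{{\mathfrak m}}
\def\Bor{{\rm B}}
\def\pic{{\rm pic}}
\def\End{{\rm End}}
\def\Spec{{\rm Spec}}
\def\supp{{\rm supp}}
\def\gr{{\rm gr}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\gf}[2]{\left[\frac{#1}{#2}\right]}

\begin{document}

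\title[Torus actions on periodic exotic spheres]{A logarithmic bound for torus actions on periodic exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h\ge 2$. We prove that if the normal invariant of a homotopy $n$-sphere has nonzero $K(h)$-local logarithm at some prime, then every torus acting smoothly and effectively on it has rank at most $C_h\log n$, where $C_h$ depends only on~$h$. This applies to the spheres representing $\beta_t$ for all $p\ge 5$ and $t\ge 2$, and to all but finitely many of the $K(h)$-locally nontrivial members of any $v_h$-periodic family. The degree of symmetry of these spheres is therefore $O(\log^2 n)$, where the published bounds are linear in~$n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Exotic spheres are less symmetric than the standard sphere. One measure of this is the \emph{degree of symmetry}, the largest dimension of a compact Lie group that acts smoothly and effectively. For $S^n$ it is $n(n+1)/2$, while Hsiang showed that for an exotic sphere of large dimension it is less than $n^2/8+1$~\cite{Hsiang}. The most symmetric exotic spheres bound parallelizable manifolds. For those that do not, Straume proved the bound $3(n+1)/2$~\cite{Straume}. For those that do not even bound spin manifolds, Lawson and Yau showed that the only connected groups that can act are tori~\cite{LY}.

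These results suggest that the symmetry of a homotopy sphere is governed by its class in the stable homotopy groups of spheres. The problem of making this precise goes back to Hsiang and Hsiang~\cite{HH} and was developed by Schultz~\cite{Schultz75,Schultz85}. Much of what is known about those groups is organized into $v_h$-periodic families, such as the $\beta$- and $\gamma$-families~\cite{MRW}, and recent work has concentrated on constructing actions on the corresponding spheres. Botvinnik and Quigley obtain actions from Mahowald invariants, and ask whether the degree of symmetry of a $v_h$-periodic sphere is at least~$h$~\cite{BQ}. For odd $p$, Kuhn, Quigley and Wang show that almost all members of a periodic family admit an action of the cyclic group of order~$p$~\cite{KQW}.

Less is known about upper bounds. The known obstructions impose congruences on the dimensions of fixed sets, e.g., see~\cite[Theorem~4.18]{Schultz75} and~\cite[Theorem~8.4]{KQW}. A fixed congruence still allows tori whose rank is proportional to~$n$. For the $\beta$-family at a given prime $p\ge5$, we know of no published bound on the rank or on the degree of symmetry that is better than linear.

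This paper gives a logarithmic bound at every height $h\ge 2$. Applying Rezk's logarithm to the normal invariant defines a homomorphism $\ell_h\colon\Theta_n\to\pi_nL_{K(h)}\bS$ on the group of homotopy $n$-spheres. We show that if $\ell_h(\Sigma)\ne 0$ and a torus of rank $r$ acts smoothly and effectively on~$\Sigma$, then
\begin{equation}\label{eq:main}
r\le C_h\log_2 n .
\end{equation}
There is no hypothesis on the isotropy groups or the fixed sets, and $C_h$ does not depend on the prime. It follows that the degree of symmetry of $\Sigma$ is at most $4(C_h\log_2n)^2$. So a homotopy sphere with much symmetry is invisible at all small heights $h\ge2$, which is a statement in the direction converse to the question of~\cite{BQ}.

We do not decide whether the rank is bounded independently of $n$, except for actions with a fixed point and connected isotropy groups. The question from~\cite{HH} of whether every exotic sphere admits a circle action also remains open.

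\subsection*{Motivation for the construction}
The proof combines three ideas from elsewhere.

The first is that rank forces Adams--Novikov filtration. Knapp proved this for compact Lie groups with their invariant framings, using that a maximal torus acts freely~\cite{Knapp}. In the $K(h)$-local category classes of high filtration vanish. A torus acting on a sphere is far from free, and the work is to remove the contributions of the points with large isotropy groups.

The second is to assemble an equivariant cohomology theory from the Borel cohomology of fixed sets, as in Grojnowski's elliptic cohomology~\cite{Grojnowski}. The isotropy filtration of such a theory produces a Cousin complex, as in Greenlees' work on rational torus-equivariant spectra~\cite{Greenlees}. We stabilize only by finitely many characters, as one does with an incomplete universe~\cite{Lewis}. The theory then remembers that a representation of dimension $n$ has few isotropy groups of small corank. A random restriction, in the style of circuit complexity~\cite{FSS}, turns this count into a vanishing statement.

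The third is Rezk's logarithm~\cite{Rezk}. Obstructing actions through an equivariant normal invariant is the method of Schultz~\cite{Schultz75} and of~\cite{KQW}. The normal invariant is a multiplicative class, defined only modulo the $J$-homomorphism. At heights $h\ge2$ the logarithm makes it additive and kills the indeterminacy.

\subsection*{Outline and overview of results}
In~\S\ref{sec:theory} we attach a filtered spectrum $\Gamma_\Lambda$ to a representation of a torus and a finite set of characters~$\Lambda$. We identify the first page of its spectral sequence with an explicit complex of generalized fractions (Proposition~\ref{prop:cousin}).

In~\S\ref{sec:normal} we define $\ell_h$, and show that a torus action on $\Sigma$ with a fixed point lifts $\ell_h(\Sigma)$ to $\Gamma_\Lambda$, where $\Lambda$ is the set of weights at the fixed point (Proposition~\ref{prop:lift}).

In~\S\ref{sec:sparse} we prove that the complex is exact in low degrees when each character involves few coordinates (Proposition~\ref{prop:exact}).

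In~\S\ref{sec:bound} we reduce to that case and prove~\eqref{eq:main} (Theorem~\ref{thm:main}).

In~\S\ref{sec:families} we compute $\ell_h$ on periodic families (Proposition~\ref{prop:periodic}) and treat the $\beta$- and $\gamma$-families.

Appendix~\ref{app} collects what we use about local cohomology, the logarithm, and nilpotence.

\subsection*{Notation and conventions}
Fix a prime $p$ and a height $h\ge2$. Let $L$ denote $K(h)$-localization and put $R=L\bS$. Let $E$ be Morava $E$-theory, $\fm\subset E_0$ the maximal ideal, and $k=E_0/\fm$. An $E$-module is \emph{residual} if its homotopy groups lie in even degrees and are annihilated by~$\fm$. The integer $N\ge2$ is the nilpotence exponent of~\S\ref{app:nil}; it can be chosen to depend only on~$h$. Limits and colimits of spectra are homotopy limits and colimits.

Let $T$ be a torus of rank $r$ with character lattice $\widehat T$. A \emph{subspace} is a $\Q$-linear subspace $X\subset\widehat T\otimes\Q$. It determines the quotient torus $T_X$ with character lattice $\widehat T\cap X$, and the subtorus $H_X=\ker(T\to T_X)$. For a $T$-space $Y$, we write $Y^X$ for the fixed set of $H_X$; this increases with~$X$. For a real representation $V$ of $T$ we choose a complex structure on $V/V^T$, and call the characters occurring there the \emph{weights} of~$V$.

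Homotopy spheres have dimension $n\ge5$, and actions on them are smooth.

\section{Cohomology glued from fixed spheres}\label{sec:theory}

Throughout this section, $V$ is a real representation of $T$ of dimension $n$, and $\Lambda$ is a finite set of nonzero characters containing the weights of~$V$. A \emph{flat} is a subspace spanned by a subset of~$\Lambda$.

\subsection{Orbits with connected isotropy}
Let $\cO$ be the $\infty$-category of orbits $T/H$ with $H$ a subtorus. A based $T$-space $Y$ determines a presheaf of spectra on~$\cO$ by $\underline Y(T/H)=\Sigma^\infty Y^H$. This assignment preserves smash products and cofiber sequences. For a spectrum $M$, let $\{Y,Y';M\}$ be the spectrum of maps of presheaves $\underline Y\to M\wedge\underline Y'$. Evaluation on the free orbit gives a map
\begin{equation}\label{eq:ev}
\{Y,Y';M\}\to F(Y,M\wedge Y')^{hT}.
\end{equation}

\begin{lem}\label{lem:stratum}
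Suppose that away from the base point every isotropy group of $Y$ has identity component $H_X$. Then evaluation on $T/H_X$ is an equivalence
$$\{Y,Y';M\}\simeq F(Y,M\wedge Y'^X)^{hT_X}.$$
\end{lem}
\begin{proof}
The full subcategory of $\cO$ on $T/H_X$ is $BT_X$. The space of maps $T/H\to T/H_X$ is $T_X$ if $H\subset H_X$ and is empty otherwise. Correspondingly, $Y^H$ is $Y$ or the base point. Hence $\underline Y$ is the left Kan extension of its restriction to $BT_X$.
\end{proof}

\subsection{The spectra $\Gamma_\Lambda$ and $\Bor_\Lambda$}
Put $W=\bigoplus_{\lambda\in\Lambda}\C_\lambda$ and $Y_j=S^{V\oplus jW}$. For a point of $V\oplus jW$, the identity component of the isotropy group is $H_X$ for a flat $X$, which we call the flat of the point. A \emph{lower set} is a set $\cS$ of subspaces that is closed under passing to smaller subspaces. Define
$$Y_j(\cS)=\{\infty\}\cup\bigcup_{X\in\cS}Y_j^X .$$
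This consists of the base point and the points whose flat lies in~$\cS$. It is a subcomplex of~$Y_j$ for any $T$-CW structure with $\infty$ as a vertex.

\begin{defn}\label{defn:Gamma}
For a $K(h)$-local spectrum $M$ and a lower set $\cS$, define
\begin{align*}
\Gamma_\Lambda(\cS;M)&=L\colim_j\,\{Y_j(\cS),S^{jW};M\},\\
\Bor_\Lambda(\cS;M)&=L\colim_j\,F(Y_j(\cS),M\wedge S^{jW})^{hT}.
\end{align*}
The transition maps smash with $S^W$ and restrict along $Y_{j+1}(\cS)\subset S^W\wedge Y_j(\cS)$. We omit $\cS$ when it is the set of all subspaces. We write $\Gamma^{<c}_\Lambda(M)$ and $\Bor^{<c}_\Lambda(M)$ when it is the set of subspaces of dimension less than~$c$.
\end{defn}

Both constructions are exact in $M$ and contravariant in $\cS$. They are covariant for inclusions $\Lambda\subset\Lambda'$, by the same recipe as for the transition maps. The map~\eqref{eq:ev} induces a natural map $\Gamma_\Lambda(\cS;M)\to\Bor_\Lambda(\cS;M)$, and
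$$\Bor_\Lambda(M)\simeq F(S^V,M)^{hT}$$
is independent of~$\Lambda$.

\begin{lem}\label{lem:MV}
Let $\{\cS_U\}_{U\in\cP}$ be an increasing family of lower subsets of $\cS$, indexed by a finite poset. Suppose that for each flat $X\in\cS$, the set $\{U\mid X\in\cS_U\}$ has a least element. Then $\Gamma_\Lambda(\cS;M)\simeq\lim_U\Gamma_\Lambda(\cS_U;M)$, and likewise for~$\Bor_\Lambda$.
\end{lem}
\begin{proof}
For each equivariant cell of $Y_j(\cS)$ other than the base point, the set of $U$ for which $Y_j(\cS_U)$ contains the cell has a least element, and so has contractible nerve. Hence $Y_j(\cS)$ is the homotopy colimit of the based $T$-spaces $Y_j(\cS_U)$. Finite limits of spectra commute with $\colim_j$ and with~$L$.
\end{proof}

\subsection{The Cousin complex}\label{sec:cousin}
For a subspace $X$ of dimension $c$, put $A_X=E^0(BT_X)/\fm$. A character $\lambda\in X$ has an Euler class $e(\lambda)\in A_X$, and $A_X$ is the power series ring over $k$ on the Euler classes of a basis of $\widehat T\cap X$. Since the formal group has height $h$, for a nonzero integer $a$ we have
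\begin{equation}\label{eq:scale}
e(a\lambda)=u\cdot e(\lambda)^q,\qquad q=p^{h\,v_p(a)},\quad u\in k[\![e(\lambda)]\!]^\times .
\end{equation}
In particular, a prime ideal that contains the Euler classes of some characters contains the Euler class of every character in their rational span.

Let $Q_X$ be the $c$th local cohomology of $A_X$ at its maximal ideal. We write its elements as generalized fractions; see~\S\ref{app:fractions}.

\begin{defn}\label{defn:complex}
Let $\cC^c(\Lambda,V)=\bigoplus_XQ_X$, where the sum is over the flats of dimension~$c$. Define $\delta\colon\cC^c\to\cC^{c+1}$ as follows. The component $Q_X\to Q_{X'}$ is zero unless $X\subset X'$ and $V^X\ne V^{X'}$, and in that case it is
\begin{equation}\label{eq:delta}
\gf{a}{t_1,\dots,t_c}\longmapsto\gf{a}{t_1,\dots,t_c,\,e(V^{X'}/V^X)} .
\end{equation}
Here $e(V^{X'}/V^X)$ is the product, with multiplicity, of the Euler classes of the weights in $X'\setminus X$.
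\end{defn}

Let $\gr^c\Gamma_\Lambda$ be the fiber of $\Gamma_\Lambda^{<c+1}\to\Gamma_\Lambda^{<c}$, and let $\Bor_\Lambda^{\ge c}$ be the fiber of $\Bor_\Lambda\to\Bor_\Lambda^{<c}$.

\begin{prop}\label{prop:cousin}
Let $M$ be a residual $E$-module.
\begin{enumerate}
\item The homotopy of $\Bor_\Lambda^{\ge c}(M)$ lies in degrees congruent to $n+c$ modulo~$2$.
\item The homotopy of $\gr^c\Gamma_\Lambda(M)$ lies in the same degrees, and in each of them it is $\pi_0M\otimes_k\cC^c(\Lambda,V)$. The boundary map $\pi_*\gr^c\to\pi_{*-1}\gr^{c+1}$ is $\pm\delta$. In particular, $\delta^2=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $A=E^0(BT)/\fm=k[\![x_1,\dots,x_r]\!]$ and $\bM=F(S^V,M)^{hT}$. By the Thom isomorphism, the homotopy of $\bM$ lies in degrees congruent to $n$. In each such degree it is $\cM\cdot u_V$, where $u_V$ is the Thom class and $\cM=(\pi_0M)[\![x_1,\dots,x_r]\!]$. The $A$-module $\cM$ is flat, being a summand of a product of copies of a Noetherian ring.

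For a flat $X$, put $s_X=\prod_{\lambda\in\Lambda\setminus X}e(\lambda)$. If $\cS$ is the set of subspaces of $X$, then $Y_j(\cS)$ is the sphere of $(V\oplus jW)^X$. Restriction to this sphere is multiplication by the Euler class of its normal space. The colimit defining $\Bor_\Lambda(\cS;M)$ is therefore $\bM[s_X^{-1}]$. This is already $K(h)$-local, since it is an $E$-module whose homotopy is killed by~$\fm$.

To a prime $\mathfrak q\subset A$ associate the flat spanned by those $\lambda\in\Lambda$ with $e(\lambda)\in\mathfrak q$. Then $s_X\notin\mathfrak q$ exactly when the flat of $\mathfrak q$ is contained in~$X$. As a module over $F(BT_+,E)$, the spectrum $\bM$ defines a sheaf of spectra supported on $\Spec\,A$. Apply Lemma~\ref{lem:MV} to the poset of flats in~$\cS$. It identifies $\Bor_\Lambda(\cS;M)$ with the sections of this sheaf over the open set of primes whose flat lies in~$\cS$. The fibers of the restriction maps are therefore local cohomology spectra, whose homotopy is computed from the local cohomology of $\cM$ by the spectral sequence of~\cite{GM}.

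For (1), the support is the union $Z$ of the closed subsets cut out by the flats of dimension~$c$, which is empty or has codimension~$c$. By flatness, $H^i_Z(\cM)=0$ for $i<c$. The cohomology of the complement of $Z$ is a derived limit over the flats of dimension less than $c$, so it vanishes above degree $c-1$. Hence $H^i_Z(\cM)=0$ for $i>c$ as well, and (1) follows.

For (2), we first treat $\Bor_\Lambda$. Its $c$th layer is a sum of spectra $\Bor_X$ over the flats of dimension~$c$. If $t$ is a system of parameters of $A_X$, then $\Bor_X$ is the local cohomology of $\bM[s_X^{-1}]$ along $(t)$. Its homotopy is $H^c_{(t)}(\cM[s_X^{-1}])\cdot u_V$ in degrees congruent to $n+c$, and zero in the others. The boundary map has no component from $\Bor_X$ to $\Bor_{X'}$ unless $X\subset X'$, as one sees by restricting to the subspaces of~$X'$. If $X\subset X'$, put $P=H^c_{(t)}(\cM[s_{X'}^{-1}])$ and $s=s_X/s_{X'}$. The element $s$ acts injectively on $P$, and the component is the projection
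\begin{equation}\label{eq:proj}
P[s^{-1}]\to P[s^{-1}]/P=H^{c+1}_{(t,s)}(\cM[s_{X'}^{-1}]).
\end{equation}

Likewise $\gr^c\Gamma_\Lambda(M)$ is a sum of spectra $\Gamma_X$, obtained by replacing $Y_j(\cS)$ with the quotient of $Y_j^X$ by the points of smaller flat. By Lemma~\ref{lem:stratum}, $\Gamma_X$ is the spectrum $\Bor_X$ formed for the torus $T_X$, the set $\Lambda\cap X$, and the representation~$V^X$. So its nonzero homotopy groups are $(\pi_0M\otimes Q_X)\cdot u_{V^X}$. The map $\Gamma_X\to\Bor_X$ is pullback along $T\to T_X$, and is given by
\begin{equation}\label{eq:embed}
\gf at u_{V^X}\longmapsto\gf at\,e(V/V^X)^{-1}u_V .
\end{equation}
This map is injective. Indeed, $A$ is a power series ring over $A_X$, and $s_X$ acts injectively on $H^c_{(t)}(\cM)$ because it is nonzero modulo the maximal ideal of~$A_X$. Composing~\eqref{eq:embed} with~\eqref{eq:proj} and using $e(V/V^X)=e(V^{X'}/V^X)\,e(V/V^{X'})$ gives~\eqref{eq:delta}.
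\end{proof}

\begin{rmk}\label{rmk:sub}
Let $U$ be a subspace, and filter the lower set of all subspaces of $U$ by dimension. The layers of the resulting tower are the sums of the $\Gamma_X$ with $X\subset U$. So Proposition~\ref{prop:cousin}(2) holds for this tower with the complex $\cC(\Lambda\cap U,V^U)$ of the torus~$T_U$.
\end{rmk}

\section{The logarithm of the normal invariant}\label{sec:normal}

\subsection{The homomorphism $\ell_h$}
Let $\cD$ be a stable symmetric monoidal $\infty$-category, with Picard spectrum $\pic(\cD)$ and endomorphism ring $\End(\mathbf 1)$. Let $\mathfrak f$ be the fiber of a map $ko\to\pic(\cD)$. Both maps
$$gl_1\End(\mathbf 1)\to\Sigma^{-1}\pic(\cD)\to\mathfrak f$$
are $K(h)$-equivalences, because Eilenberg--Mac Lane spectra and $ko$ are $K(h)$-acyclic for $h\ge2$. Rezk's logarithm (see~\S\ref{app:log}) therefore extends uniquely to a map
\begin{equation}\label{eq:log}
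\ell\colon\mathfrak f\to L\End(\mathbf 1).
\end{equation}
For the $J$-homomorphism $ko\to\pic({\rm Sp})$, the fiber is the spectrum $g/o$ with zeroth space~$G/O$.

Let $\nu\colon\Theta_n=\pi_n({\rm Top}/O)\to\pi_n(G/O)$ be the normal invariant. If some framing of $\Sigma$ represents $\alpha\in\pi_n\bS=\pi_nG$, then $\nu(\Sigma)$ is the image of $\alpha$ up to sign, e.g., see~\cite{KM,MM}.

\begin{defn}
Define $\ell_h\colon\Theta_n\to\pi_nR$ by $\ell_h(\Sigma)=\ell_*\nu(\Sigma)$.
\end{defn}

\subsection{The equivariant lift}
Let $T$ act on a homotopy sphere $\Sigma$, not necessarily effectively, with a fixed point~$x_0$. Let $V=T_{x_0}\Sigma$, and let $\Lambda$ be the set of weights of~$V$.

Let $\cO_{/\Sigma}$ be the $\infty$-category of orbits in $\cO$ with a map to $\Sigma$. Its objects are pairs $(H,x)$ with $x\in\Sigma^H$. A $T$-vector bundle $\xi$ on $\Sigma$ defines a presheaf of spectra $S^\xi$ on $\cO_{/\Sigma}$, whose value at $(H,x)$ is the sphere of~$\xi_x^H$. Let $\overline\Sigma$ be the fiber of $\underline{\Sigma_+}\to\underline{S^0}$.

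\begin{lem}\label{lem:collapse}
There are equivalences $\overline\Sigma\simeq\underline{S^V}$ of presheaves on $\cO$, and $S^{T\Sigma}\simeq S^V$ of presheaves on $\cO_{/\Sigma}$. After forgetting the action, the second is a fiber homotopy trivialization of $T\Sigma-V$ whose class in $[\Sigma,G/O]=\pi_n(G/O)$ is $\pm\nu(\Sigma)$.
\end{lem}
\begin{proof}
Choose an invariant metric and a radius smaller than its injectivity radius. Collapsing the complement of the ball about $x$ gives an equivariant family of maps $c_x\colon\Sigma\to S^{T_x\Sigma}$. For a subtorus $H$, the closed manifold $\Sigma^H$ is an integral homology sphere~\cite[Chapter~III]{Bredon}. For $x\in\Sigma^H$ the map $c_x^H$ collapses it onto a disk, so it is a homology isomorphism; this includes the case where $\Sigma^H$ is two points. Thus the maps $c_x$ identify $S^{T\Sigma}$ with the pullback of $\overline\Sigma$, and $c_{x_0}$ identifies $\overline\Sigma$ with~$\underline{S^V}$.

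Nonequivariantly, this trivialization comes from collapsing onto a neighborhood of the diagonal, so homeomorphisms preserve it. For the standard sphere it is homotopic to the one induced by the linear trivialization $T_xS^n\oplus\R x=\R^{n+1}$. For $\Sigma$ it is therefore induced by the isomorphism of tangent microbundles coming from a homeomorphism $\Sigma\cong S^n$. Up to sign, this is the definition of $\nu(\Sigma)$.
\end{proof}

\begin{prop}\label{prop:lift}
The class $\ell_h(\Sigma)$ lies in the image of the composite
$$\pi_0\Gamma_\Lambda(R)\to\pi_0F(S^V,R)^{hT}\to\pi_0F(S^V,R)=\pi_nR .$$
\end{prop}
\begin{proof}
Let $\cD_0$ be the smallest stable subcategory of presheaves on $\cO_{/\Sigma}$ containing all the $S^\xi$. It is closed under smash products. Let $\cD$ be obtained from $\cD_0$ by formally inverting $S^W$. The cyclic permutation of $(S^W)^{\wedge3}$ is homotopic to the identity, since ${\rm SO}(3)$ is connected. Under this condition the formal inversion is the colimit of the sequence of functors $S^W\wedge(-)\colon\cD_0\to\cD_0$~\cite[\S2]{Robalo}. Hence
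$$\End_\cD(\mathbf 1)\simeq\colim_j\,\{\Sigma_+\wedge S^{jW},S^{jW};\bS\}.$$
Restricting along $\underline{S^V}\simeq\overline\Sigma\to\underline{\Sigma_+}$ and changing coefficients along $\bS\to R$ gives a map
\begin{equation}\label{eq:toGamma}
L\End_\cD(\mathbf 1)\to\Gamma_\Lambda(R).
\end{equation}

Each $S^{\C_\lambda}$ with $\lambda\in\Lambda$ is invertible in~$\cD$. So is $S^V$, and so is $S^{T\Sigma}$ by Lemma~\ref{lem:collapse}. The functors $P\mapsto S^{P\otimes T\Sigma}$ and $P\mapsto S^{P\otimes V}$ on real inner product spaces take direct sums to smash products. Group completing them and taking the difference gives a map $ko\to\pic(\cD)$, with fiber $\mathfrak f$. The equivalence $S^{T\Sigma}\simeq S^V$ lifts $1\in\pi_0ko$ to a class $\tilde\nu\in\pi_0\mathfrak f$. Applying~\eqref{eq:log} and then~\eqref{eq:toGamma} to $\tilde\nu$ gives a class in $\pi_0\Gamma_\Lambda(R)$.

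It remains to find its image in $\pi_nR$. Forgetting the action is a symmetric monoidal functor from $\cD_0$ to local systems of spectra on~$\Sigma$. It inverts $S^W$, so it extends to~$\cD$. The composite $ko\to\pic(\cD)\to F(\Sigma_+,\pic({\rm Sp}))$ is multiplication by $T\Sigma-V$ followed by the $J$-homomorphism. We obtain a map $\mathfrak f\to F(\Sigma_+,g/o)$, which sends $\tilde\nu$ to $\pm\nu(\Sigma)$ by Lemma~\ref{lem:collapse}. The logarithm is natural for the ring map $\End_\cD(\mathbf 1)\to F(\Sigma_+,\bS)$ and commutes with $F(\Sigma_+,-)$. So the image is $\pm\ell_h(\Sigma)$.
\end{proof}

\section{Exactness for sparse characters}\label{sec:sparse}

The complex $\cC(\Lambda,V)$ depends on $\Lambda$ only through its flats. When manipulating it, we therefore only require that each weight of $V$ be a rational multiple of an element of~$\Lambda$.

\subsection{Changing one weight}

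\begin{lem}\label{lem:primitive}
In the notation of~\eqref{eq:scale}, $\cC(\Lambda,V\oplus\C_{a\lambda})\cong\cC(\Lambda,V\oplus q\,\C_\lambda)$.
\end{lem}
\begin{proof}
Multiply $Q_X$ by the unit $u$ if $\lambda\in X$, and by $1$ otherwise. This intertwines the differentials~\eqref{eq:delta}.
\end{proof}

Let $\mu$ be a primitive character spanning a flat, and let $H=\ker\mu$. Write $\Lambda|_H$ for the set of nonzero restrictions of elements of~$\Lambda$. Its flats are the quotients $X/\mu$ of the flats $X$ containing~$\mu$.

\begin{lem}\label{lem:ses}
There is a short exact sequence of complexes
$$0\to\cC^{\bullet-1}(\Lambda|_H,V|_H)\to\cC^\bullet(\Lambda,V\oplus\C_\mu)\to\cC^\bullet(\Lambda,V)\to0 .$$
On $Q_X$, the second map is multiplication by $e(\mu)$ if $\mu\in X$, and is the identity otherwise.
\end{lem}
\begin{proof}
The second map is a chain map by~\eqref{eq:delta}, and it is surjective by~\S\ref{app:fractions}. For $\mu\in X$ we have $A_X/e(\mu)=A_{X/\mu}$, and
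$$\gf{\bar a}{\bar t}\longmapsto\gf{a}{e(\mu),\,t}$$
identifies $Q_{X/\mu}$ with the kernel of $e(\mu)$ on~$Q_X$. These identifications commute with~\eqref{eq:delta}, since $e(V^{X'}/V^X)$ reduces modulo $e(\mu)$ to the corresponding Euler class for~$V|_H$.
\end{proof}

\subsection{Sparse pairs}
Fix a splitting $T=T_0\times(S^1)^m$, with coordinate characters $\mu_1,\dots,\mu_m$ on the second factor. The \emph{support} of a vector in $\widehat T\otimes\Q$ is the set of $i\in\{1,\dots,m\}$ for which its $\mu_i$-coordinate is nonzero. The support of a subspace is the union of the supports of its vectors. Let $\pi_i\colon\widehat T\to\widehat T$ set the $\mu_i$-coordinate to zero.

\begin{defn}\label{defn:sparse}
The pair $(\Lambda,V)$ is \emph{$w$-sparse in $m$ coordinates} if, for some such splitting,
\begin{enumerate}
\item each element of $\Lambda$ has support of size at most $w$;
\item $\pi_i(\Lambda)\subset\Lambda\cup\{0\}$ for each $i$; and
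\item for each $i$, some nonzero multiple of $\mu_i$ is a weight of $V$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:exact}
If $(\Lambda,V)$ is $w$-sparse in $m$ coordinates and $cw<m$, then $H^c(\cC(\Lambda,V))=0$.
\end{prop}
\begin{proof}
We use induction on $c$, the case $c<0$ being trivial. By Lemma~\ref{lem:primitive} we may assume that all weights are primitive and that $V$ contains $\bigoplus_i\C_{\mu_i}$.

Suppose that $V=V'\oplus\C_\mu$, where $V'$ also contains $\bigoplus_i\C_{\mu_i}$. The kernel $H$ of $\mu$ is the product of a torus with the coordinate circles outside the support of~$\mu$. So $(\Lambda|_H,V'|_H)$ is $w$-sparse in at least $m-w$ coordinates. Since $(c-1)w<m-w$, its complex is exact in degree $c-1$. By Lemma~\ref{lem:ses}, $H^c(\cC(\Lambda,V))$ injects into $H^c(\cC(\Lambda,V'))$. Trivial summands of $V$ play no role, so we are reduced to $V=\bigoplus_i\C_{\mu_i}$.

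For $I\subset\{1,\dots,m\}$, put $V_I=\bigoplus_{i\notin I}\C_{\mu_i}$. Let $\cC_I\subset\cC(\Lambda,V_I)$ be the subcomplex on the flats whose support contains~$I$. Let $i\notin I$ and $I'=I\cup\{i\}$. The differential for $V_{I'}$ only passes from $X$ to flats $X+\Q\mu_j$ with $j\notin I'$. It does not change whether $i$ lies in the support. So the surjection of Lemma~\ref{lem:ses}, followed by projection onto the flats with $i$ in their support, is a surjective chain map $\cC_I\to\cC_{I'}$. Its kernel is
\begin{equation}\label{eq:kernel}
\bigoplus_{i\notin\supp X}Q_X\ \oplus\ \bigoplus_{\mu_i\in X'}\ker\big(e(\mu_i)\colon Q_{X'}\to Q_{X'}\big),
\end{equation}
where both sums are over flats whose support contains~$I$. The second sum is a subcomplex.

By Definition~\ref{defn:sparse}(2), the assignment $X\mapsto X'=X\oplus\Q\mu_i$ is a bijection between the two index sets, with inverse~$\pi_i$. We have $A_{X'}=A_X[\![e(\mu_i)]\!]$. The part of the differential going from the first sum to the second sends $\gf at\in Q_X$ to $\gf a{t,\,e(\mu_i)}\in Q_{X'}$. This is an isomorphism onto the kernel of $e(\mu_i)$. Hence~\eqref{eq:kernel} is acyclic.

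It follows that $\cC(\Lambda,V)=\cC_\emptyset$ is quasi-isomorphic to $\cC_{\{1,\dots,m\}}$. A flat of dimension $c$ has support of size at most $cw<m$, so the latter complex is zero in degree~$c$.
\end{proof}

\begin{rmk}
For $V=\bigoplus_i\C_{\mu_i}$ the last complex has zero differential. So $H^1\ne0$ as soon as $\Lambda$ contains a character of full support, however large $m$ is. This is why we do not stabilize by all representations of~$T$.
\end{rmk}

For a subspace $U$, let $\cS_U^{<c}$ be the set of subspaces of $U$ of dimension less than~$c$.

\begin{cor}\label{cor:null}
Suppose that the pair $(\Lambda\cap U,V^U)$ for the torus $T_U$ is $w$-sparse in $m$ coordinates. If $c\ge1$ and $(c+N)w<m$, then
$$\Gamma_\Lambda(\cS_U^{<c+N};R)\to\Gamma_\Lambda(\cS_U^{<c};R)$$
is zero on homotopy groups.
\end{cor}
\begin{proof}
Let $M$ be residual and $c\le b\le c+N$. By Remark~\ref{rmk:sub}, the spectral sequence of the finite tower for $\Gamma_\Lambda(\cS_U^{<b};M)$ begins with the terms of $\pi_0M\otimes\cC(\Lambda\cap U,V^U)$ in degrees $0,\dots,b-1$. By Proposition~\ref{prop:exact}, its second page is concentrated in degree $b-1$. So the homotopy of $\Gamma_\Lambda(\cS_U^{<b};M)$ lies in degrees congruent to $n+b-1$. Now apply Lemma~\ref{lem:parity}.
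\end{proof}

\section{The bound on the rank}\label{sec:bound}

In this section $V$ is a representation of $T$ with finite kernel, and $d$ is the number of distinct lines spanned by its weights. The weights span $\widehat T\otimes\Q$, so $r\le d\le n/2$. We assume $r\ge1$.

\subsection{A random set of coordinates}

\begin{lem}\label{lem:random}
Let $w=\lfloor2N\log_2(d+1)\rfloor+1$. There are linearly independent weights $\nu_1,\dots,\nu_m$ with $m\ge r/2$ and the following property. If a vector $\sum a_i\nu_i$ lies in the span of at most $N$ weights, then at most $w$ of the coefficients $a_i$ are nonzero.
\end{lem}
\begin{proof}
Choose a basis $\nu_1,\dots,\nu_r$ of $\widehat T\otimes\Q$ consisting of weights, with dual basis $\xi_1,\dots,\xi_r$. For a subspace $F$ spanned by at most $N$ weights and a set $J$ of at most $N$ indices, put
$$b(F,J)=\{i\mid\xi_i|_F\text{ is not in the span of the }\xi_j|_F\text{ with }j\in J\}.$$
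There are at most $(d+1)^N(r+1)^N\le(d+1)^{2N}$ such pairs $(F,J)$. Choose $S\subset\{1,\dots,r\}$ uniformly at random. The probability that $S$ contains some $b(F,J)$ of size greater than $w$ is at most $(d+1)^{2N}2^{-w-1}<1/2$. The probability that $|S|\ge r/2$ is at least~$1/2$. So we may fix $S$ with $|S|\ge r/2$ that contains no such set.

Let $v=\sum_{i\in S}a_i\nu_i$ lie in a subspace $F$ as above. Choose $J$ outside $S$ so that the $\xi_j|_F$ with $j\in J$ form a basis for the span of the $\xi_j|_F$ with $j\notin S$. Then $|J|\le N$ and $b(F,J)\subset S$, so $|b(F,J)|\le w$. Since $\xi_j(v)=0$ for $j\in J$, we have $a_i=0$ for $i\notin b(F,J)$. The weights indexed by $S$ therefore have the required property.
\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{thm:vanish}
Suppose that $r>12N^4\log_2(d+1)$, and let $\Lambda_0$ be the set of weights of~$V$. After replacing $T$ by a suitable finite cover, the map
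$$\Gamma_{\Lambda_0}(R)\to F(S^V,R)^{hT}$$
is zero on homotopy groups.
\end{thm}
\begin{proof}
Take $w$ and $\nu_1,\dots,\nu_m$ from Lemma~\ref{lem:random}, and let $D$ be the span of the~$\nu_i$. Since $w\le3N\log_2(d+1)$, we have
\begin{equation}\label{eq:m}
m>6N^4\log_2(d+1)\ge N^2(N+1)w .
\end{equation}

\emph{Step 1: splittings.} Let $\cP$ be the finite poset of subspaces spanned by $D$ and fewer than $N$ weights. Its nerve has dimension less than~$N$. For each $U\in\cP$, choose a complement $U=F_U\oplus D$ spanned by fewer than $N$ weights, and let $\rho_U\colon U\to D$ be the projection.

Choose an integer $q\ge1$ so that $\rho_U(\widehat T\cap U)\subset\bigoplus_i\Z\,\nu_i/q$ for all~$U$. Put $\mu_i=\nu_i/q$, and replace $T$ by the finite cover with character lattice $\widehat T+\sum_i\Z\mu_i$. For the new lattice,
$$\widehat T\cap U=(\widehat T\cap F_U)\oplus\Z\mu_1\oplus\dots\oplus\Z\mu_m .$$
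This gives a splitting $T_U=T_{F_U}\times(S^1)^m$ for each $U$, with its own projections $\pi_i^U$. With respect to it, the support of $\lambda\in U$ is the support of $\rho_U(\lambda)\in D$ in the basis~$\mu_i$. If $\lambda\in U$ is a weight, then $\rho_U(\lambda)$ lies in $F_U+\Q\lambda$, which is spanned by at most $N$ weights. By Lemma~\ref{lem:random}, its support has size at most~$w$.

\emph{Step 2: enlarging the set of characters.} We define finite sets $\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_N$. Given $\Lambda_j$, let $\Lambda_{j,U}$ be the set of nonzero characters obtained from $\Lambda_j\cap U$ by applying any subset of the projections~$\pi_i^U$. Put $\Lambda_{j+1}=\Lambda_j\cup\bigcup_U\Lambda_{j,U}$. We claim that every element of $\Lambda_j$ has the form
\begin{equation}\label{eq:form}
\lambda+\kappa,\qquad\lambda\text{ a weight or zero},\quad\kappa\in D,\quad|\supp\,\kappa|\le jw .
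\end{equation}
This is clear for $j=0$. If $\lambda+\kappa\in U$, then $\lambda\in U$. The support of $\lambda+\kappa$ in $U$ then lies in the union of the supports of $\rho_U(\lambda)$ and~$\kappa$, which has size at most $(j+1)w$. The projections $\pi_i^U$ change $\lambda+\kappa$ by a vector of $D$ supported in this union. This proves the claim.

It also shows that for $j<N$, the pair $(\Lambda_{j,U},V^U)$ is $Nw$-sparse in $m$ coordinates.

\emph{Step 3: vanishing on the flats of small dimension.} For $0\le j\le N$, put $c_j=N(N+1-j)$ and
$$G_j(U)=\Gamma_{\Lambda_j}(\cS_U^{<c_j};R).$$
These are contravariant functors on $\cP$, with natural maps $G_j\to G_{j+1}$. Fix $U$ and let $\Lambda'=\Lambda_j\cup\Lambda_{j,U}$, so that $\Lambda'\cap U=\Lambda_{j,U}$. Then $G_j(U)\to G_{j+1}(U)$ factors through
$$\Gamma_{\Lambda'}(\cS_U^{<c_j};R)\to\Gamma_{\Lambda'}(\cS_U^{<c_j-N};R).$$
We have $c_j\cdot Nw<m$ by~\eqref{eq:m}, so this map is zero on homotopy groups by Corollary~\ref{cor:null}.

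The skeleta of the nerve of $\cP$ give $\lim_UG_j(U)$ a natural filtration with at most $N$ layers. Each layer is a product of shifts of values of~$G_j$. Hence each map $\pi_*\lim G_j\to\pi_*\lim G_{j+1}$ raises the filtration, and the composite $\pi_*\lim G_0\to\pi_*\lim G_N$ is zero.

We have $c_N=N$. If $X$ is a flat of $\Lambda_N$ of dimension less than $N$, then $X+D\in\cP$ by~\eqref{eq:form}, and it is the least element of $\cP$ containing~$X$. By Lemma~\ref{lem:MV}, $\lim G_N\simeq\Gamma^{<N}_{\Lambda_N}(R)$. The map $\Gamma_{\Lambda_0}(R)\to\Gamma_{\Lambda_N}^{<N}(R)$ factors through $\lim G_0$, so it is zero on homotopy groups.

\emph{Step 4: conclusion.} Let $y\in\pi_*F(S^V,R)^{hT}=\pi_*\Bor_{\Lambda_N}(R)$ be the image of a class in $\pi_*\Gamma_{\Lambda_0}(R)$. By Step~3 it maps to zero in $\pi_*\Bor^{<N}_{\Lambda_N}(R)$, so it lifts to $\pi_*\Bor_{\Lambda_N}^{\ge N}(R)$. By Proposition~\ref{prop:cousin}(1), Lemma~\ref{lem:parity} applies to the sequence $\Bor_{\Lambda_N}^{\ge N}\to\dots\to\Bor_{\Lambda_N}^{\ge0}=\Bor_{\Lambda_N}$. Hence $y=0$.
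\end{proof}

\subsection{Actions on homotopy spheres}
Put $C_h=13N^4$.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a homotopy $n$-sphere with $\ell_h(\Sigma)\ne0$, and let a torus of rank $r$ act smoothly and effectively on~$\Sigma$.
\begin{enumerate}
\item If there is a fixed point at which the weights span $d$ distinct lines, then $r\le12N^4\log_2(d+1)$.
\item In all cases, $r\le C_h\log_2n$.
\end{enumerate}
\end{thm}
\begin{proof}
The tangent representation at a fixed point is faithful. If the inequality in (1) fails, pass to the finite cover of Theorem~\ref{thm:vanish}, which still acts on~$\Sigma$. Proposition~\ref{prop:lift} then gives $\ell_h(\Sigma)=0$, a contradiction.

For (2), Borel's formula for torus actions on homology spheres shows that some subtorus of rank at least $r-1$ has a fixed point~\cite[Chapter~III]{Bredon}. Applying (1) to it gives $r-1\le12N^4\log_2(n/2+1)$.
\end{proof}

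\begin{cor}\label{cor:degree}
If $\ell_h(\Sigma)\ne0$, the degree of symmetry of $\Sigma$ is at most $4(C_h\log_2n)^2$.
\end{cor}
\begin{proof}
By the classification of simple Lie groups, a compact Lie group of rank $r$ has dimension at most~$4r^2$.
\end{proof}

\begin{cor}
If $\ell_h(\Sigma)\ne0$, the rank of a torus acting effectively on $\Sigma$ with a fixed point and connected isotropy groups is bounded in terms of $h$ alone.
\end{cor}
\begin{proof}
Every set of weights generates a saturated sublattice, so the weights form a unimodular system. Such a system spans at most $r(r+1)/2$ lines~\cite{Heller}. Theorem~\ref{thm:main}(1) gives $r\le24N^4\log_2(r+1)$.
\end{proof}

\begin{rmk}
The dependence on $d$ enters only through Lemma~\ref{lem:random}, and it cannot be removed from that lemma. Suppose the weights are all the nonzero vectors in $\{-b,\dots,b\}^r$, with $b\ge r$. The sum of any $m\le r$ weights has entries of size at most~$b^2$. It can be written as $b\lambda+\lambda'$ with $\lambda$ and $\lambda'$ weights or zero, so it lies in the span of two weights.
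\end{rmk}

\section{Periodic families}\label{sec:families}

Let $Z$ be a finite spectrum of type $h$ with a $v_h$-self-map $v\colon\Sigma^eZ\to Z$, where $e>0$. Maps $i\colon S^a\to Z$ and $j\colon Z\to\bS$ define a \emph{$v_h$-periodic family}
$$\theta_t=j\circ v^t\circ i\in\pi_{a+te}\bS .$$

\begin{prop}\label{prop:periodic}
Suppose that $\Sigma^{te}Z$ is the suspension spectrum of a finite connected complex, and that $\Sigma^{te}v$ and $\Sigma^{te}i$ come from maps of spaces. This holds for all large~$t$. If a framing of $\Sigma$ represents $\theta_t$ after localization at $p$, then $\pm\ell_h(\Sigma)$ is the image of $\theta_t$ in $\pi_*R$.
\end{prop}
\begin{proof}
The hypothesis holds for large $t$ by the Freudenthal suspension theorem. Apply Lemma~\ref{lem:logid} to $j\circ v^t\colon\Sigma^{te}Z\to\bS$, and restrict along the map of spaces $\Sigma^{te}i$. This shows that the logarithm sends $1+\theta_t\in\pi_*gl_1\bS$ to the image of~$\theta_t$.
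\end{proof}

\begin{cor}\label{cor:family}
For all large $t$ such that $\theta_t$ is nonzero in $\pi_*L_{K(h)}\bS$, the conclusions of Theorem~\ref{thm:main} and Corollary~\ref{cor:degree} hold for every homotopy sphere representing~$\theta_t$.
\end{cor}

At odd primes, every class in $\pi_n\bS$ of $p$-power order with $n\ge5$ is represented by a homotopy sphere~\cite{KM}.

\begin{ex}[The $\beta$-family]
Let $p\ge5$. The class $\beta_t$ has degree $n=2t(p^2-1)-2p$ and is defined by the self-map $v_2$ of the Smith--Toda complex $V(1)$~\cite{Smith}. It is nonzero in $\pi_nL_{K(2)}\bS$ by the computation of Shimomura and Yabe~\cite{SY}; see also~\cite{Behrens}. The complex $\Sigma^{te}Z$ has cells in dimensions $n$ through $n+2p$, and $e=2p^2-2$. The hypothesis of Proposition~\ref{prop:periodic} therefore holds when $n\ge2p^2+2p$, and hence for all $t\ge2$.

So for every $p\ge5$ and $t\ge2$, a torus acting effectively on a homotopy sphere representing $\beta_t$ has rank at most $C_2\log_2n$. Since $\ell_2$ is a nonzero homomorphism to a $p$-local group, the same bound holds for a proportion at least $1-1/p$ of all homotopy spheres of this dimension.
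\end{ex}

\begin{ex}[The $\gamma$-family]
Let $p\ge7$. The class $\gamma_t$ is defined by the self-map $v_3$ of $V(2)$~\cite{Toda,MRW}. For $t\not\equiv0,\pm1$ modulo $p$, its image in the third cohomology of the height~$3$ Morava stabilizer algebra is nonzero~\cite{KS}. It is therefore nonzero on the $3$-line of the $K(3)$-local Adams--Novikov spectral sequence. Differentials there have length at least $2p-1$, so $\gamma_t$ is nonzero in $\pi_*L_{K(3)}\bS$. Corollary~\ref{cor:family} applies to all large such~$t$.
\end{ex}

\appendix
\section{Background}\label{app}

\subsection{Generalized fractions}\label{app:fractions}
Let $A$ be a power series ring in $c$ variables over a field, and $Q$ its $c$th local cohomology at the maximal ideal. For $c=0$ this is the field itself. A system of parameters $t=(t_1,\dots,t_c)$ presents $Q$ as a quotient of $A[(t_1\cdots t_c)^{-1}]$, and $\gf at$ denotes the class of $a/(t_1\cdots t_c)$. Every element has this form for some~$t$. A fraction is unchanged when its numerator and one denominator are multiplied by the same element, provided the denominators remain a system of parameters. Permuting the denominators changes it by the sign of the permutation.

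Let $x$ be one of the variables. The long exact sequence in local cohomology for multiplication by $x$ shows that $x$ is surjective on~$Q$. It also identifies the kernel with the top local cohomology of $A/x$, through $\gf{\bar a}{\bar t}\mapsto\gf a{x,\,t}$.

\subsection{The logarithm}\label{app:log}
The Bousfield--Kuhn functor $\Phi$ takes based spaces to $T(h)$-local spectra and has the following properties~\cite{Bousfield,Kuhn}.
\begin{enumerate}
\item It depends only on the component of the base point, and it commutes with mapping out of finite complexes.
\item There is a natural equivalence $\Phi\Omega^\infty\simeq L_{T(h)}$.
\item Let $Z$ be a finite complex of type $h$ with an unstable $v_h$-self-map~$v$. Then $F(Z,\Phi Y)$ is naturally equivalent to the telescopic spectrum $\Phi_vY$ built from ${\rm Map}_*(Z,Y)$. For $Y=\Omega^\infty M$, the latter is $v^{-1}F(Z,M)\simeq F(Z,L_{T(h)}M)$.
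\end{enumerate}
For an $E_\infty$-ring $B$, Rezk's logarithm~\cite{Rezk} is the natural map
$$\ell\colon gl_1B\to L\,gl_1B\simeq L\Phi(GL_1B)\simeq L\Phi(\Omega^\infty B)\simeq LB ,$$
where the middle equivalence is induced by $g\mapsto g-1$.

\begin{lem}\label{lem:logid}
Let $Z$ be as in {\rm(3)} and connected, and let $f\colon Z\to\Omega^\infty B$ be a based map. Then $\ell\circ(1+f)\colon\Sigma^\infty Z\to LB$ is homotopic to $f$ followed by $B\to LB$.
\end{lem}
\begin{proof}
By (3) there is a natural map $\tau\colon[Z,Y]\to[\Sigma^\infty Z,\Phi Y]$. Together, (2) and (3) give a natural automorphism of the functor $M\mapsto F(Z,L_{T(h)}M)$. By the Yoneda lemma it is induced by an automorphism $u$ of $L_{T(h)}\Sigma^\infty Z$. Thus $\tau(g)=L_{T(h)}g\circ u$ for every spectrum $M$ and every $g\colon Z\to\Omega^\infty M$. By naturality of $\tau$, the middle equivalence in the definition of $\ell$ carries $\tau(1+f)$ to $\tau(f)$. Cancelling $u$ gives the claim.
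\end{proof}

\subsection{Nilpotence}\label{app:nil}
Let $I$ be the fiber of $R\to E$, and $I^j$ its $K(h)$-local smash powers. By the theorem of Hopkins and Ravenel~\cite[Chapter~8]{Ravenel}, in the form given in~\cite[\S\S3--4]{Mathew}, there is an integer $N\ge2$ such that $I^N\to R$ is null. The corresponding statement holds already in the $E$-local category.

For $p>h+1$ one may take $N=h^2+h+1$. Indeed, the category of $E_*E$-comodules then has injective dimension $h^2+h$~\cite[\S2]{Pstragowski}. So in the $E$-local category, a composite of $h^2+h+1$ maps that vanish on $E$-homology is null. Only finitely many primes remain, so $N$ can be chosen to depend only on~$h$.

\begin{lem}\label{lem:parity}
Let $G_N\to G_{N-1}\to\dots\to G_0$ be natural transformations of exact endofunctors of $K(h)$-local spectra that lift to $E$-linear functors on $E$-modules. Suppose there is an integer $\epsilon$ such that, for every residual $M$, the homotopy of $G_i(M)$ lies in degrees congruent to $i+\epsilon$ modulo~$2$. Then $\pi_*G_N(R)\to\pi_*G_0(R)$ is zero.
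\end{lem}
\begin{proof}
Put $P_j=L(E\wedge I^j)$, the cofiber of $I^{j+1}\to I^j$. The Morava $K$-homology of $E$ is even and the unit is injective on it, so that of $I$ is odd. By the K\"unneth theorem, $P_j/\fm=(E/\fm)\wedge I^j$ is a $j$-fold shift of a residual module. Hence the homotopy of $G_i(P_j)/\fm\simeq G_i(P_j/\fm)$ lies in degrees congruent to $i+j+\epsilon$.

The same then holds for $G_i(P_j)$. Indeed, let $P$ be a $K(h)$-local $E$-module and $u\in\fm$. If $\pi_s(P/u)=0$, then $u$ is surjective on the derived $u$-complete module $\pi_sP$, which is therefore zero. Apply this to a regular sequence generating~$\fm$.

By parity, $G_{i+1}(P_j)\to G_i(P_j)$ is zero on homotopy groups. So the image in $\pi_*G_i(I^j)$ of any class in $\pi_*G_{i+1}(I^j)$ lifts to $\pi_*G_i(I^{j+1})$. After $N$ steps, the image in $\pi_*G_0(R)$ of any class in $\pi_*G_N(R)$ lifts to $\pi_*G_0(I^N)$. It vanishes because $I^N\to R$ is null.
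\end{proof}

\end{document}
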